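\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bn}{\{-1,1\}^n}
\newcommand{\zo}{\{0,1\}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\val}{val}

\title{Nearly tight bounds for recovering weighted voting schemes\\ from some of their power indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bennett, De, Servedio and Vlatakis-Gkaragkounis studied how to find a linear threshold function (LTF) on $n$ variables that matches, to Euclidean error $\eps$, a given subset of the power indices of an unknown LTF. Their running times were $\poly(n)\cdot2^{\poly(1/\eps)}$ for the Chow parameters and, under a restriction on the threshold, $2^{\poly(\log n,1/\eps)}$ for the Shapley indices. We improve both and prove nearly matching lower bounds.

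For the Chow parameters we obtain time $\tilde O(n^2)\cdot2^{\tilde O(\log^2(1/\eps))}$, and time $\tilde O(n^2/\eps^4)$ when at least $\log_2(2/\eps)$ voters are unspecified. Under the Exponential Time Hypothesis, the exponent $\log^2(1/\eps)$ is optimal up to $\log\log(1/\eps)$ factors, already with $0.99\log_2(1/\eps)$ unspecified voters. The algorithm rests on an optimal robust version of Chow's theorem, which also improves the best bounds for the problem with complete information.

For the Shapley indices we give a deterministic algorithm that handles all weighted voting games in time $O(n)+2^{\poly(1/\eps)}$, and we show that the problem is NP-hard for inverse polynomial $\eps$.
\end{abstract}

\section{Introduction}

\subsection{Background: Power indices and their inversion}

A voter's weight can be a poor guide to her influence. With weights $6,3,2$ and quota $6$, the first voter is a dictator although the others hold almost half of the weight. Power indices measure influence directly. We consider the two standard ones for linear threshold functions (LTFs) $f(x)=\sign(w\cdot x-\theta)$ on $\bn$, namely the Chow parameters (or Banzhaf indices) and the Shapley indices.

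The inverse problem asks for an LTF with prescribed indices. Chow \cite{Chow} proved that an LTF is determined by its Chow parameters, and O'Donnell and Servedio \cite{OS} gave the first approximation scheme for recovering it. De, Diakonikolas, Feldman and Servedio \cite{DDFS} reduced the running time to $\tilde O(n^2)\cdot(1/\eps)^{O(\log^2(1/\eps))}$. For the Shapley indices, De, Diakonikolas and Servedio \cite{DDS} gave an approximation scheme for games whose threshold is not too extreme. Diakonikolas and Pavlou \cite{DP} showed that the exact inverse problems are intractable.

\subsection{The Partial Inverse Power Index Problem}

Those algorithms need all of the indices. Bennett, De, Servedio and Vlatakis-Gkaragkounis \cite{BDSV} introduced the version in which only some are supplied.

For $f:\bn\to\R$ let $\chi(f)=(\E[f(x)x_i])_{i=0}^n$ be the vector of \emph{Chow parameters}, where $x$ is uniform and $x_0=1$. A \emph{game} consists of weights $w_i\ge0$ and a quota $0<\theta\le\sum_iw_i$. A coalition wins if its weight is at least $\theta$. The \emph{Shapley index} $\phi_i(f)$ of player $i$ in a game $f$ is the probability that, when the players arrive in random order, the arrival of $i$ first makes the coalition win.\footnote{The normalization in \cite{BDSV} is $2\phi_i$. This affects only constant factors.} A subscript $S$ restricts a vector to the coordinates in $S$, and $\|\cdot\|$ is the Euclidean norm.

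\begin{definition}[\cite{BDSV}]
In the \emph{Partial Chow Parameters Problem} the input is $n$, $\eps$, a set $S\subseteq\{0,\dots,n\}$ and $\chi_S(f)$ for an unknown LTF $f$. The goal is to find weights and a threshold for an LTF $g$ with $\|\chi_S(g)-\chi_S(f)\|\le\eps$. The \emph{Partial Shapley Indices Problem} is the same with games, $S\subseteq[n]$ and $\phi_S$. The voters in $[n]\setminus S$ are called \emph{missing}, and $m$ denotes their number.
\end{definition}

The first problem is solved in \cite{BDSV} in time $\poly(n)\cdot2^{\poly(1/\eps)}$. The second is solved there in time $2^{\tilde O(\log^{18}n/\eps^{24})}$, provided that the threshold is not too extreme and $\eps$ exceeds a fixed negative power of $n$. We know of no later improvement.

\subsection{Our results}

Our first result makes the dependence on $1/\eps$ quasi-polynomial, and polynomial once enough voters are missing. Logarithms are binary.

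\begin{theorem}[Informal statement]\label{thm:i1}
The Partial Chow Parameters Problem can be solved in time $\tilde O(n^2/\eps^4)$ if $m\ge\log(2/\eps)$, and in time $\tilde O(n^2)\cdot(1/\eps)^{O((m+1)\log\log(1/\eps))}$ otherwise. In particular, time $\tilde O(n^2)\cdot(1/\eps)^{O(\log(1/\eps)\log\log(1/\eps))}$ always suffices.
\end{theorem}

One would like time $\poly(n,1/\eps)$ for every $m$. Under the Exponential Time Hypothesis (ETH) this is impossible, and the transition at $m\approx\log(1/\eps)$ is sharp.

\begin{theorem}[Informal statement]\label{thm:i2}
Under ETH, the Partial Chow Parameters Problem cannot be solved in time $\poly(n)\cdot(1/\eps)^{o(\log(1/\eps)/\log\log(1/\eps))}$. For every fixed $\gamma>0$, this holds even when $m\ge(1-\gamma)\log(1/\eps)$.
\end{theorem}

Theorem~\ref{thm:i1} uses a structural result of independent interest.

\begin{theorem}[Informal statement]\label{thm:i3}
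If an LTF and a function with values in $[-1,1]$ have Chow parameters within $\eps^{O(\log\log(1/\eps))}$ of each other, then they are $\eps$-close. Every LTF is $\eps$-close to an LTF with integer weights at most $\sqrt n\cdot(1/\eps)^{O(\log\log(1/\eps))}$.
\end{theorem}

The best previous exponent in both statements was $O(\log^2(1/\eps))$ \cite{DDFS}. The exponent $\log\log(1/\eps)$ cannot be improved in either, by a construction of H{\aa}stad \cite{Has}; see \cite{DDFS}. As a consequence, the running time of \cite{DDFS} for the problem with complete information drops to $\tilde O(n^2)\cdot(1/\eps)^{O(\log\log(1/\eps))}$.

For the Shapley indices we replace quasi-polynomial time in $n$ by linear time, and remove the side conditions.

\begin{theorem}[Informal statement]\label{thm:i4}
The Partial Shapley Indices Problem can be solved deterministically in time $O(n)+2^{\tilde O(1/\eps^8)}$, for all games and all $\eps$. It is NP-hard for $\eps=n^{-5}$, and under ETH there is a $c>0$ such that it cannot be solved in time $\poly(n)\cdot2^{1/\eps^c}$.
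\end{theorem}

Three questions remain open: the factor $(\log\log(1/\eps))^2$ between the exponents in Theorems~\ref{thm:i1} and~\ref{thm:i2}, the correct power of $1/\eps$ in Theorem~\ref{thm:i4}, and the existence of a fully polynomial scheme when all Chow parameters are given.

\subsection{Our techniques for the Chow problem}

It is easy to match given Chow parameters by a linear form clipped to $[-1,1]$ \cite{TTV,DDFS}. The difficulty is to round this function to an LTF. A clipped form is the average of an LTF over a random threshold, and $\log(2/\eps)$ missing voters with weights $\frac12,\frac14,\dots$ can supply that randomness. If fewer voters are missing, we guess their parameters and round using Theorem~\ref{thm:i3}.

To prove Theorem~\ref{thm:i3}, we rescale $w\cdot x-\theta$ so that it lies in $[-1,1]$ with probability about $\eps$. This concentration forces the weights to be close to integer combinations of at most $\log(1/\eps)$ generators. Our proof of that fact adapts ideas from inverse Littlewood--Offord theory: the Fourier level sets of Hal\'asz \cite{Hal}, their dual sets as used by Nguyen and Vu \cite{NV}, and the greedy progressions of Tao and Vu \cite{TV}. We then replace the generators by a vertex of a linear program, as in \cite{MTT,DS}. The program retains the approximate relations among the generators, and this is what keeps its determinants small.

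For the lower bound, the weights of $q$ missing voters encode an assignment to about $q^2/\log q$ Boolean variables, and the digits of $O(q)$ given parameters check the clauses. A symmetrization prevents the parameters of the auxiliary variables from depending on anything that the reduction cannot predict.

\subsection{Our techniques for the Shapley problem}

We show that every Shapley vector is close to that of a game with $\poly(1/\eps)$ players of nonzero weight. As in \cite{BDSV}, the proof has two cases, in the manner of Servedio's critical index \cite{Ser}, but here the tail is measured in $\ell_1$. A tail of small weights behaves like an ``ocean'' in the sense of Shapiro and Shapley \cite{SS}, and can be replaced by a few equal players. A rapidly decaying tail can be merged into one player.

For hardness, a near-dictator and many padding players let us read the vertex degrees of a 3-uniform hypergraph from the Shapley indices. We then reduce from 3-Partition. The use of that problem, and of a linear functional that forces most of the triples, is in the spirit of the reduction of Deza, Levin, Meesum and Onn \cite{DLMO} for hypergraph degree sequences.

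\subsection{Organization}

Section~\ref{sec:back} collects standard facts. Section~\ref{sec:struct} proves Theorem~\ref{thm:i3}, Section~\ref{sec:chow} proves Theorems~\ref{thm:i1} and~\ref{thm:i2}, and Section~\ref{sec:shap} proves Theorem~\ref{thm:i4}.

\section{Background}\label{sec:back}

\subsection{Linear threshold functions}

We set $\sign(0)=1$ and $t_+=\max\{t,0\}$, and $\clip(t)$ is the point of $[-1,1]$ nearest to $t$. For an affine form $\ell$ we write $\|\ell\|$ for the norm of its coefficient vector, so that $\|\ell\|^2=\E[\ell^2]$. Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\|\chi(f)-\chi(g)\|^2\le\E[(f-g)^2].
\end{equation}
Every LTF on $K$ variables has a representation with integer weights and threshold of magnitude $2^{O(K\log K)}$ \cite{MTT}. In our algorithms, arithmetic operations have unit cost.

\subsection{Shapley indices}

Give the players independent uniform arrival times in $[0,1]$. For a nondecreasing function $Z$ on $[0,1]$, let $\tau_Z(a)$ be the measure of $\{p:Z(p)<a\}$. If $Z(p)$ is the total weight of the players other than $i$ who arrive by time $p$, then conditioning on the arrival time of $i$ gives
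\begin{equation}\label{eq:pivot}
\phi_i=\E[\tau_Z(\theta)-\tau_Z(\theta-w_i)].
\end{equation}

\begin{fact}\label{fact:rank}
For any real quota, a player who is no heavier than each of $k$ other players is pivotal with probability at most $1/(k+1)$.
\end{fact}

Indeed, at most one player is pivotal, and exchanging the positions of two players shows that the heavier one is pivotal at least as often as the lighter one.

The \emph{dual} of a game declares a coalition winning when its complement loses in the original game. It is a game with the same weights and, by reversing the order of arrival, the same Shapley indices.

\subsection{Complexity assumptions}

We use ETH in its randomized form: no bounded-error algorithm decides 3SAT on $N$ variables in time $2^{o(N)}$. By sparsification \cite{IPZ} and the standard linear-size reduction, the same then holds for 1-in-3-SAT with at most $N$ variables and $N$ clauses. In that problem each clause has three literals, exactly one of which must be true.

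In 3-Partition we are given $3q$ integers in $(B/4,B/2)$ with sum $qB$, and must split them into $q$ sets of sum $B$. This is NP-hard even when $B$ is written in unary \cite{GJ}.

\section{A structural theorem for LTFs}\label{sec:struct}

\begin{theorem}\label{thm:hinge}
For every LTF $f$ and every $0<\eps\le1/4$ there is an affine form $\ell'$ with
\[
\|\ell'\|\le(1/\eps)^{O(\log\log(1/\eps))}\qquad\text{and}\qquad\E[(1-f\ell')_+]\le2\eps .
\]
\end{theorem}

Put $L=\log(1/\eps)$. By decreasing $\eps$ we may assume that $L$ exceeds a large constant. Write $f=\sign(\ell)$, where $\ell(x)=w\cdot x-\theta$ does not vanish on the cube, and rescale $\ell$ so that
\begin{equation}\label{eq:scale}
\Pr[|\ell|<1]\le\eps\le\Pr[|\ell|\le1].
\end{equation}
Call a family of reals \emph{separated} if any two of its members differ by more than $1$.

\subsection{Arithmetic structure of the weights}

\begin{lemma}\label{lem:nu}
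There is a function $\nu:\R\to[0,1]$ such that:
\begin{enumerate}
\item[(a)] $\nu(0)=0$ and $\nu(a+b)\le\nu(a)+\nu(b)$;
\item[(b)] $\sum_i\nu(w_i)^2\le2L$;
\item[(c)] $\nu(a)\ge(\eps/60)\min\{1,|a|\}$;
\item[(d)] a separated family on which $\nu\le1/4$ has at most $64/\eps$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\int_{-1}^1(1-|\xi|)e^{i\xi t}\,d\xi=2(1-\cos t)/t^2$ is nonnegative, and is at least $0.9$ for $|t|\le1$. Substituting $t=\ell(x)$ and taking expectations gives
\[
0.9\,\eps\le\int_{-1}^1(1-|\xi|)\prod_i|\cos(w_i\xi)|\,d\xi .
\]
Hence the set $\Xi$ of $\xi\in[-1,1]$ with $\prod_i|\cos(w_i\xi)|\ge\eps/4$ has measure $|\Xi|\ge\eps/2$. Define
\[
\nu(a)=\Big(\frac1{|\Xi|}\int_\Xi\sin^2(a\xi)\,d\xi\Big)^{1/2}.
\]
Part (a) follows from $|\sin(s+t)|\le|\sin s|+|\sin t|$ and Minkowski's inequality. For (b), the bound $\cos^2t\le\exp(-\sin^2t)$ gives $\sum_i\sin^2(w_i\xi)\le2\ln(4/\eps)\le2L$ on $\Xi$.

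For (c), let $a\ne0$ and $0<t<1$. Since $|\sin s|\ge\frac2\pi\operatorname{dist}(s,\pi\Z)$, the set of $\xi\in[-1,1]$ with $|\sin(a\xi)|\le t\min\{1,|a|\}$ has measure at most $9t$. For $t=\eps/36$ this is at most $|\Xi|/2$, which gives (c).

For (d), let $J(a)=|\Xi|^{-1}\int_\Xi e^{2ia\xi}\,d\xi$. By Plancherel, $\int_\R|J|^2=\pi/|\Xi|\le2\pi/\eps$. As $\nu(b)\le|b|$, we have $\nu\le1/2$ on the interval of radius $1/4$ around each member of the family. There $\operatorname{Re}J=1-2\nu^2\ge1/2$. These intervals are disjoint and each contributes at least $1/8$ to $\int|J|^2$, so there are at most $16\pi/\eps$ of them.
\end{proof}

\begin{lemma}\label{lem:gap}
For some $d\le L$ there are $u\in\R^d$, integers $q_1,\dots,q_d\ge2$, reals $\eps/60\le\nu_1\le\dots\le\nu_d\le1$, and vectors $B_1,\dots,B_d\in\Z^n$ and $e\in\R^n$, such that:
\begin{enumerate}
\item $w=\sum_ju_jB_j+e$, with $\|e\|\le100\sqrt L/\eps$ and $\|B_j\|\le\sqrt{2L}\,q_j/\nu_j$.
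\item $\prod_jq_j\le64/\eps^2$.
\item Each $j$ is of one of two types. If $j$ is \emph{free}, then $1/\nu_j\le4Lq_j$. If $j$ is \emph{bound}, then there is $R_j\in\Z^d$ with $|R_j\cdot u|\le1$, where $R_{jj}=q_j$, $|R_{jt}|\le q_t$ for $t<j$, and $R_{jt}=0$ for $t>j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We process the weights in nondecreasing order of $\nu(w_i)$. Suppose that generators $u_1,\dots,u_{j-1}$ and lengths $q_1,\dots,q_{j-1}$ have been chosen. Call a real number \emph{spanned} if it is within $1$ of $\sum_{t<j}k_tu_t$ for some integers $|k_t|<q_t$.

If the next weight $w_i$ is spanned, take these $k_t$ as the $i$th entries of the vectors $B_t$ and let $e_i$ be the error. When $|w_i|\le1$, use $k_t=0$ for all $t$. If $w_i$ is not spanned, it becomes the generator $u_j$, with $B_{ji}=1$ and $e_i=0$. All entries not specified here are zero. For a new generator, put
\[
\nu_j=\nu(u_j),\qquad\kappa_j=\max\{2,\lceil1/(4L\nu_j)\rceil\}.
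\]
Since $|u_j|>1$, we have $\nu_j\ge\eps/60$. If $qu_j$ is spanned by the earlier generators for some integer $1\le q<\kappa_j$, let $q_j$ be the least such $q$ and declare $j$ bound. Otherwise let $q_j=\kappa_j$ and declare $j$ free. In both cases $q_j\ge2$, and item 3 holds.

The sums $\sum_jk_ju_j$ with $0\le k_j<q_j$ form a separated family. To see this, consider the last index at which two coefficient vectors differ. In particular the subset sums of the generators are separated. So after fixing all other variables, at most one of the $2^d$ assignments to the generators' variables gives $|\ell|\le1$. By \eqref{eq:scale}, $d\le L$.

If $q_j\ge3$ then $(q_j-1)\nu_j\le1/(4L)$. The sums that use only such generators therefore have $\nu\le1/4$, and Lemma~\ref{lem:nu}(d) gives $\prod_{q_j\ge3}q_j\le64/\eps$. The other lengths contribute at most $2^d\le1/\eps$. This proves item 2.

We have $|e_i|\le\min\{1,|w_i|\}$, so parts (b) and (c) of Lemma~\ref{lem:nu} give $\|e\|^2\le2L(60/\eps)^2$. Finally, the entries of $B_j$ are smaller than $q_j$ in magnitude and vanish unless $\nu(w_i)\ge\nu_j$. By part (b), at most $2L/\nu_j^2$ indices $i$ satisfy this inequality. This proves item 1.
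\end{proof}

\subsection{Proof of Theorem~\ref{thm:hinge}}

Let $X$ be the set of $x\in\bn$ such that $|e\cdot x|\le L\|e\|$ and $|B_j\cdot x|\le L\|B_j\|$ for all $j$. By Hoeffding's inequality, $\Pr[x\notin X]\le2(L+1)\exp(-L^2/2)$. For unknowns $(\theta',u')\in\R^{d+1}$ put
\[
\ell'(x)=\sum_ju_j'\,(B_j\cdot x)+e\cdot x-\theta',
\]
and impose the following linear constraints:
\begin{enumerate}
\item[(i)] $f(x)\ell'(x)\ge\min\{1,|\ell(x)|\}$ for every $x\in X$;
\item[(ii)] $R_j\cdot u'=R_j\cdot u$ for every bound $j$;
\item[(iii)] $\sign(\theta)\theta'\ge0$, and $\sign(u_j)u_j'\ge0$ for every $j$.
\end{enumerate}
The point $(\theta,u)$ is feasible and the feasible region lies in an orthant, so the region has a vertex. The vectors $R_j$ are linearly independent, being in triangular form. Hence the vertex solves a nonsingular system $M(\theta',u')=b$ of $d+1$ tight constraints that includes all equations in (ii). The matrix $M$ is integral, so $|\det M|\ge1$.

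Give the column of $\theta'$ the scale $D_0=1$, and the column of $u'_t$ the scale $D_t=q_t/\nu_t\ge1$. Give the row $R_j$ the scale $\nu_j$, and every other row the scale $2L^2$. Denote the row scales by $\alpha_r$. Then
\[
|M_{rt}|\le\alpha_rD_t\qquad\text{and}\qquad|b_r|\le\alpha_r\cdot100L^2/\eps .
\]
For the row $R_j$, this holds because $|R_{jt}|\le q_t=\nu_tD_t\le\nu_jD_t$ for $t\le j$, and $|b_r|\le1\le60\nu_j/\eps$. For rows from (i) it follows from the definition of $X$ and item 1 of Lemma~\ref{lem:gap}. For rows from (iii) it is immediate.

In the product $\prod_r\alpha_r\prod_tD_t$, the factors $\nu_j$ of the bound indices cancel. By Cramer's rule and the Leibniz expansion, each coordinate of the vertex has magnitude at most
\[
(d+1)!\cdot\frac{100L^2}{\eps}\cdot(2L^2)^{d+1}\prod_jq_j\prod_{j\text{ free}}\frac1{\nu_j}
\;\le\;2^{O(L\log L)}\Big(\prod_jq_j\Big)^2\;=\;2^{O(L\log L)}.
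\]
Since $\|e\|$ and all $\|B_j\|$ are $2^{O(L)}$, it follows that $\|\ell'\|=2^{O(L\log L)}$.

On $X$, constraint (i) shows that $(1-f\ell')_+$ is at most the indicator of $|\ell|<1$. This contributes at most $\eps$ to the expectation, by \eqref{eq:scale}. By Cauchy--Schwarz, the complement of $X$ contributes at most
\[
(1+\|\ell'\|)\Pr[x\notin X]^{1/2}\le2^{O(L\log L)}\exp(-L^2/4)\le\eps.\tag*{\qed}
\]

\subsection{Consequences}

\begin{corollary}\label{cor:robust}
For $0<\eps\le1/4$ there is $W=(1/\eps)^{O(\log\log(1/\eps))}$ such that every LTF $f$ satisfies the following.
\begin{enumerate}
\item If $G:\bn\to[-1,1]$ and $\|\chi(f)-\chi(G)\|\le1/W$, then $\E|f-G|\le\eps$.
\item There is an affine form with integer coefficients and norm at most $\sqrt n\,W$ whose sign agrees with $f$ on all but an $\eps$ fraction of the cube.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\ell'$ from Theorem~\ref{thm:hinge} with parameter $\eps'=\eps/5$. Multiply the inequality $1\le f\ell'+(1-f\ell')_+$ by $|f-G|=f\cdot(f-G)\in[0,2]$ and take expectations. This gives
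\[
\E|f-G|\le\E[(f-G)\ell']+4\eps'\le\|\ell'\|\cdot\|\chi(f)-\chi(G)\|+4\eps',
\]
which proves item 1.

For item 2, Markov's inequality gives $\Pr[f\ell'\le1/2]\le4\eps'$. Put $\Lambda=\sqrt{(n+1)/\eps'}$ and round the coefficients of $\Lambda\ell'$ to the nearest integers. The rounding error is a form of norm at most $\sqrt{n+1}/2$. By Chebyshev's inequality its magnitude reaches $\Lambda/2$ with probability at most $\eps'$.
\end{proof}

\section{The Partial Chow Parameters Problem}\label{sec:chow}

\subsection{Matching the parameters by a bounded function}

The next lemma is a version for subsets $S$ of the reconstruction procedure of \cite{DDFS}, which builds on \cite{TTV}. We include a short proof.

\begin{lemma}\label{lem:descent}
Given $0<\delta<1$ and $a\in\R^S$ with $\|a-\chi_S(f)\|\le\delta$ for some Boolean $f$, one can find in time $\tilde O(n^2/\delta^4)$ a vector $v\in\R^S$ such that, with probability $0.99$, the function $G_v(x)=\clip(\sum_{i\in S}v_ix_i)$ satisfies $\|\chi_S(G_v)-\chi_S(f)\|\le7\delta$.
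\end{lemma}

\begin{proof}
Let $H(t)=\int_0^t\clip(s)\,ds$, so that $H(t)\ge|t|-1/2$, and let $\Phi(v)=\E[H(v\cdot x)-f(x)(v\cdot x)]$. Then $\Phi(0)=0$, $\Phi\ge-1/2$, and $\nabla\Phi(v)=\chi_S(G_v)-\chi_S(f)$. Since $\clip$ is $1$-Lipschitz and the $x_i$ are orthonormal,
\[
\Phi(v-y)\le\Phi(v)-\nabla\Phi(v)\cdot y+\|y\|^2/2 .
\]
Start at $v=0$. In each round, use $a$ and $\tilde O(n/\delta^2)$ uniform samples to compute $y$ with $\|y-\nabla\Phi(v)\|\le2\delta$, with failure probability at most $\delta^2/200$. If $\|y\|\le5\delta$, output $v$. Otherwise replace $v$ by $v-y$. This lowers $\Phi$ by at least $\|y\|^2/2-2\delta\|y\|\ge5\delta^2/2$, so it happens at most $1/(5\delta^2)$ times. We stop after that many updates in any case.
\end{proof}

\subsection{Main algorithm for the Partial Chow Parameters Problem}

\begin{theorem}\label{thm:chowalg}
Let $0<\eps\le1/4$. The algorithm below solves the Partial Chow Parameters Problem with probability at least $0.9$. Its running time is $\tilde O(n^2/\eps^4)$ if $m\ge\log(2/\eps)$, and $\tilde O(n^2)\cdot(1/\eps)^{O((m+1)\log\log(1/\eps))}$ otherwise.
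\end{theorem}

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\begin{enumerate}
\item If $m\ge r:=\lceil\log(2/\eps)\rceil$, choose missing voters $i_1,\dots,i_r$. Apply Lemma~\ref{lem:descent} to the input with $\delta=\eps/14$, and output $g(x)=\sign\big(\sum_{i\in S}v_ix_i+\sum_{j=1}^r2^{-j}x_{i_j}\big)$.
\item Otherwise let $\delta=1/(7W)$, where $W$ is given by Corollary~\ref{cor:robust} for accuracy $\eps^2/64$.
\begin{enumerate}
\item Complete the input to a vector in $\R^{n+1}$ in all possible ways, using values from a grid of mesh $\delta/\sqrt{m+1}$ in $[-1,1]$.
\item Apply Lemma~\ref{lem:descent} to each completed vector, and record the candidate $\sign(\sum_{i=0}^nv_ix_i)$.
\item Estimate $\chi_S$ of each candidate to Euclidean error $\eps/4$ by sampling. Output the candidate whose estimate is closest to the input.
\end{enumerate}
\end{enumerate}
\end{minipage}}
\end{center}

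\begin{proof}
In Step 1, the sum $Z=\sum_j2^{-j}x_{i_j}$ is uniform on the midpoints of $2^r$ equal subintervals of $[-1,1]$. For $U$ uniform on $[-1,1]$ we have $\E\sign(t+U)=\clip(t)$. Hence $|\E\sign(t+Z)-\clip(t)|\le2^{-r}$ for every $t$. Averaging $g$ over the missing voters leaves $\chi_S(g)$ unchanged and produces a function that is pointwise within $2^{-r}$ of $G_v$. By \eqref{eq:bessel}, $\|\chi_S(g)-\chi_S(f)\|\le2^{-r}+7\delta\le\eps$.

In Step 2, at most $m+1$ coordinates are unknown, so some completion is within $\delta$ of $\chi(f)$. For this completion, Lemma~\ref{lem:descent} and Corollary~\ref{cor:robust} give $\E|f-G_v|\le\eps^2/64$. Wherever the corresponding candidate $g$ differs from $f$, we have $|f-G_v|\ge1$. Thus $\Pr[f\ne g]\le\eps^2/64$, and $\|\chi(f)-\chi(g)\|\le\eps/4$ by \eqref{eq:bessel}. The selected candidate therefore has error at most $3\eps/4$.

There are $(O(\sqrt{m+1}/\delta))^{m+1}$ candidates, where $m<\log(2/\eps)$ and $1/\delta=(1/\eps)^{O(\log\log(1/\eps))}$. Producing and testing each one, with failure probability small enough for a union bound over the tests, takes time $\tilde O(n^2)\cdot\poly(1/\delta)$.
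\end{proof}

When all parameters are given there is a single candidate, and the proof shows that it is close to $f$ in Hamming distance, as in \cite{DDFS}. When $f$ is monotone, we may replace the output weights by their absolute values. This replaces the Chow parameters with $i\ge1$ by their absolute values and so does not increase the error.

\subsection{A nearly matching lower bound}

\begin{theorem}\label{thm:chowlb}
Assume ETH and fix $\gamma>0$. No bounded-error algorithm solves the Partial Chow Parameters Problem in time $\poly(n)\cdot2^{o(\log^2(1/\eps)/\log\log(1/\eps))}$, even on instances with $m\ge(1-\gamma)\log(1/\eps)$.
\end{theorem}

In this subsection we identify the cube with $\zo^n$.

\subsubsection{Simulating nonuniform measures}

Let $Pz+Qr=p$ be a system of linear equations with integer coefficients, in variables $z\in\zo^k$ and $r\in\zo^s$. Let $\mu(z)$ be the number of solutions $r$ for a given $z$. A \emph{count function} is a function on the support of $\mu$ of the form
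\[
c(z)=\#\{y\in\zo^m:v\cdot z+u\cdot y\ge\theta\},
\]
and its \emph{moment vector} is $\Gamma(c)=\sum_z\mu(z)c(z)\,(1,z)$.

\begin{lemma}\label{lem:sim}
Let $n_0=3k+s+1$ and $n=n_0+m$, and suppose that the coefficients of the system have $\poly(n)$ bits. In time $2^{O(n)}$, a vector $\Gamma$ can be converted into partial Chow data on $n$ variables with $S=\{0,\dots,n_0\}$, with the following property. If $\Gamma=\Gamma(c^*)$ for a count function $c^*$, then the data come from an LTF, and from any LTF that matches them exactly one can compute, using $2^{O(n)}$ time and evaluations, a count function $c$ with $\Gamma(c)=\Gamma$.
\end{lemma}

\begin{proof}
Let $A$ be the set of $x=(z,\rho,z',\kappa,r')\in\zo^{n_0}$ satisfying
\[
z+\rho\one=z'+2\kappa,\qquad Pz'+Qr'=(1-\rho)p+\rho(P\one+Q\one-p).
\]
Each solution $(z,r)$ of the original system yields the two points $(z,0,z,0,r)$ and $(z,1,\one-z,z,\one-r)$, and these are all the points of $A$. The fiber of $A$ over $z$ therefore has $2\mu(z)$ points. If it is nonempty, its barycenter is
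\[
\bar x(z)=(z,\tfrac12,\tfrac12\one,\tfrac12z,\tfrac12\one),
\]
which is an affine function of $z$. Let $\Pi$ be the linear map with $\Pi(1,z)=(1,\bar x(z))$. By combining the equations of $A$ with rapidly growing multipliers, we obtain one integer affine form $h$ whose zeros in $\zo^{n_0}$ are exactly $A$.

For an LTF $g(x,y)$ put $C_g(x)=\#\{y\in\zo^m:g(x,y)=1\}$. The vectors $\chi_S(g)$ and $\sum_xC_g(x)(1,x)$ determine each other through a fixed invertible affine map. We prescribe
\begin{equation}\label{eq:target}
\sum_xC_g(x)(1,x)=2^m\sum_{h(x)>0}(1,x)+2\Pi\Gamma .
\end{equation}
Suppose that $\Gamma=\Gamma(c^*)$, with $c^*$ defined by $v,u,\theta$. For large $\Lambda$, the LTF $f=\sign(\Lambda h(x)+v\cdot z+u\cdot y-\theta)$ satisfies \eqref{eq:target}.

Let $g$ be any LTF satisfying \eqref{eq:target}. Then $\sum_x(C_f(x)-C_g(x))h(x)=0$. Every term is nonnegative, because $C_f=2^m$ where $h>0$ and $C_f=0$ where $h<0$. So $C_g=C_f$ outside $A$, and
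\begin{equation}\label{eq:onA}
\sum_{x\in A}C_g(x)(1,x)=\sum_{x\in A}C_f(x)(1,x)=2\Pi\Gamma .
\end{equation}
Write $C_g(x)=G(w\cdot x)$, where $w$ is the vector of weights of $g$ on $x$, and $G$ is the nondecreasing function that counts the corresponding $y$. The function $\Delta(x)=w\cdot(x-\bar x(z))$ is affine in $x$ and sums to zero on every fiber. Since $C_f$ is constant on fibers, \eqref{eq:onA} gives $\sum_{x\in A}C_g(x)\Delta(x)=0$. Consequently
\[
\sum_{x\in A}\Big(G\big(w\cdot\bar x(z)+\Delta(x)\big)-G\big(w\cdot\bar x(z)\big)\Big)\Delta(x)=0 .
\]
Again every term is nonnegative, so $C_g(x)=G(w\cdot\bar x(z))$ throughout $A$. As $\bar x$ is affine, $c(z):=G(w\cdot\bar x(z))$ is a count function. The first $k+1$ coordinates of \eqref{eq:onA} say that $\Gamma(c)=\Gamma$.
\end{proof}

\subsubsection{Encoding a formula}

Let $q$ be a large power of two, let $b=\lceil q/\log q\rceil$, and let $N=qb$. Consider a 1-in-3-SAT instance with $N$ variables and $N$ clauses. Every instance can be padded to this form with a constant-factor increase in size. Divide the variables into $q$ groups of size $b$. Index the clauses by pairs $(t,i)$ with $t\in[q]$ and $0\le i<b$.

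An \emph{item} $\sigma=(j,\zeta)$ consists of a group $j$ and an assignment $\zeta\in\zo^b$ to it. We write $\sigma$ with $b+\log q$ bits, and $\val(\sigma)$ is the integer that they represent. For $t\in[q]$ define
\begin{align*}
F(\sigma,t)&=\sum_{i=0}^{b-1}4^i\cdot\#\{\text{literals of clause $(t,i)$ in group $j$ that are true under }\zeta\},&T_t&=\sum_{i=0}^{b-1}4^i,\\
F(\sigma,q+t)&=\begin{cases}1&\text{if }j=t,\\0&\text{otherwise,}\end{cases}&T_{q+t}&=1.
\end{align*}
Then $0\le F<4^b$. A nonnegative integer vector $\lambda$, indexed by items, satisfies
\begin{equation}\label{eq:ilp}
\sum_\sigma\lambda(\sigma)F(\sigma,t)=T_t\qquad\text{for all }t\in[2q]
\end{equation}
if and only if it is the indicator of $q$ items that form a satisfying assignment. Indeed, the last $q$ equations select one item from each group. The base-$4$ digits of the first $q$ equations then count the true literals in each clause.

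Let $M=2^{5b}$. Let $z=(\sigma,\beta,e)$, where $\beta\in\zo$ and $e\in\zo^{2q}$. When $e$ is the $t$th unit vector we write $z=(\sigma,\beta,t)$.

\begin{lemma}\label{lem:circuit}
One can construct in polynomial time a system in $O(q)$ variables for which
\[
\mu(\sigma,\beta,t)=M+(2\beta-1)F(\sigma,t),
\]
and $\mu(z)=0$ whenever $e$ is not a unit vector.
\end{lemma}

\begin{proof}
Impose $\sum_te_t=1$. Any bit that depends only on $t$ is then the sum of some coordinates of $e$, so it costs one variable and one equation. In this way we obtain the binary expansion of $t$ and, when $t\le q$, the descriptions of the $3b$ literals in the clauses $(t,\cdot)$. These are $O(b\log q)=O(q)$ bits in all.

Introduce $\xi\in\zo^{5b}$. We describe a circuit $C$ on these bits, $\sigma$ and $\xi$ that accepts exactly $F(\sigma,t)$ strings $\xi$. For $t\le q$, it reads $\xi$ as a clause index $i<b$, a position in $[3]$, and a $2b$-bit integer $\xi'$, followed by zeros. It rejects strings not of this form. It accepts if $\xi'<4^i$ and the indicated literal lies in group $j$ and is true under $\zeta$. For $t>q$, it accepts if $\xi=0$ and $j=t-q$. Multiplexers and comparators do all this with $O(b\log q)=O(q)$ AND and NOT gates.

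Introduce one more bit $\xi_0$. When $\beta=1$, require that $\xi_0=0$ or $C$ accepts. When $\beta=0$, require that $\xi_0=0$ and $C$ rejects. The number of admissible pairs $(\xi_0,\xi)$ is $M+F$ in the first case and $M-F$ in the second.

Finally, encode a NOT gate by $a'=1-a$, and an AND gate by $a_1+a_2=2a'+a''$ with output $a'$. Set the output of the final requirement equal to $1$. All auxiliary variables are determined by $(z,\xi_0,\xi)$, so the number of solutions is as claimed.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:chowlb}}

We may assume $\gamma<1$. Apply Lemma~\ref{lem:sim} to the system above, with $m=\lceil n_0/\gamma\rceil$ and $\eps=2^{-n}$. Then $m\ge q$, $n=\Theta(q)$, and $m\ge(1-\gamma)\log(1/\eps)$. Chow parameters of Boolean functions are multiples of $2^{1-n}$, so an $\eps$-approximate solution is exact.

\paragraph{A satisfying assignment gives one of few moment vectors.}
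Suppose that $\sigma_1,\dots,\sigma_q$ form a satisfying assignment. Put $U=2q2^b$, and let $c^*(\sigma,\beta,t)$ be the number of $y\in\zo^m$ with
\[
U+2\val(\sigma)+\beta\ \ge\ \sum_{j\le q}\big(U+2\val(\sigma_j)+1\big)y_j+2U\sum_{j>q}y_j .
\]
The left side is less than $2U$, so only $y=0$ and the first $q$ unit vectors can be counted. Hence $c^*$ is independent of $t$ and equals
\[
c^*(\sigma,\beta)=1+\#\{j:2\val(\sigma_j)+1\le2\val(\sigma)+\beta\}.
\]
Thus $c^*(\sigma,1)-c^*(\sigma,0)$ is the indicator of $\{\sigma_1,\dots,\sigma_q\}$. Let $s^*=\sum_{\sigma,\beta}c^*(\sigma,\beta)$, which is at most $4^b$ for large $q$. By \eqref{eq:ilp}, the $e_t$-coordinate of $\Gamma(c^*)$ is $Ms^*+T_t$.

Apart from these, $\Gamma(c^*)$ has only $O(b)$ coordinates, each a nonnegative integer at most $2^{O(b)}$. Enumerating them together with $s^*$ gives a list of $2^{O(b^2)}$ vectors that contains $\Gamma(c^*)$. The list can be written down without knowing the assignment.

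\paragraph{That moment vector reveals a satisfying assignment.}
Let $c$ be a count function with $\Gamma(c)=\Gamma(c^*)$. Put $s_t=\sum_{\sigma,\beta}c(\sigma,\beta,t)$ and $\lambda_t(\sigma)=c(\sigma,1,t)-c(\sigma,0,t)$. The $e_t$-coordinate reads
\begin{equation}\label{eq:digits}
Ms_t+\sum_\sigma\lambda_t(\sigma)F(\sigma,t)=Ms^*+T_t .
\end{equation}
Since $\mu\ge M/2$ on its support, the left side is at least $Ms_t/2$, and so $s_t\le2(s^*+1)\le4^{b+1}$. The sum in \eqref{eq:digits} therefore has magnitude at most $4^bs_t<M/2$. Also $0<T_t<M/2$. It follows that $s_t=s^*$ and that the sum equals $T_t$.

Any two of the functions $c(\cdot,\cdot,t)$ are pointwise comparable, according to the weights of the two variables $e_t$. They have equal sums, so they coincide, and $\lambda_t=\lambda$ is independent of $t$. The entries of $\lambda$ are all nonnegative or all nonpositive, according to the weight of $\beta$. Since $F\ge0$ and $T_t>0$, they are nonnegative. So $\lambda$ satisfies \eqref{eq:ilp} and describes a satisfying assignment.

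\paragraph{Running time.}
For each vector in the list, build the instance of Lemma~\ref{lem:sim}, run the supposed algorithm up to its time bound, try to decode an assignment, and test it. If the formula is satisfiable, we find a satisfying assignment with the algorithm's success probability. Otherwise we never find one. The total time is $2^{O(b^2)+O(q)+o(q^2/\log q)}=2^{o(N)}$, contradicting ETH. \qed

\section{The Partial Shapley Indices Problem}\label{sec:shap}

\subsection{A structural theorem for Shapley indices}

\begin{theorem}\label{thm:junta}
For every game $f$ and $0<\eps\le1/2$ there is a game $g$ on the same players, with at most $K=O(\eps^{-4}\log(1/\eps))$ nonzero weights, such that $\|\phi(f)-\phi(g)\|\le\eps$.
\end{theorem}

\begin{proof}
Let $k=\lceil12/\eps^2\rceil$, $H=k+\lceil2k^2\ln k\rceil$ and $K=H+k^2$. Shapley vectors are probability vectors, so $\|\phi(f)-\phi(g)\|^2\le2\max_i|\phi_i(f)-\phi_i(g)|$. It therefore suffices to match each coordinate to within $6/k$.

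Sort the weights so that $w_1\ge\dots\ge w_n$, and put $W_h=\sum_{i>h}w_i$. If $W_H=0$, take $g=f$. Otherwise there are two cases. In both, $g$ has the same quota and the same total weight as $f$.

\paragraph{Case 1: $w_{h+1}\le W_h/k^2$ for some $k\le h\le H$.}
At least $k^2$ players come after $h$. In $g$, give $k^2$ of them weight $W_h/k^2$ and the others weight zero. For $i>h$, both $\phi_i(f)$ and $\phi_i(g)$ are at most $1/k$, by Fact~\ref{fact:rank}.

Fix $i\le h$ and condition on the arrival times of the other players in $[h]$. Let $Y(p)$ be their weight at time $p$. In either game, let $X(p)$ be the weight at time $p$ of the players after $h$. Then $\E X(p)=pW_h$ and $\operatorname{Var}X(p)\le W_h^2/(4k^2)$.

For a level $a$, compare $\tau=\tau_{Y+X}(a)$ with $\bar\tau=\tau_{\bar Z}(a)$, where $\bar Z(p)=Y(p)+pW_h$. The number $\bar\tau$ is fixed by the conditioning and is the same in both games. The function $\bar Z$ increases at rate at least $W_h$. So if $\tau>\bar\tau+t$, then at $p=\bar\tau+t$ we have $Y(p)+X(p)<a$ and $\bar Z(p)\ge a+tW_h$. If $\tau<\bar\tau-t$, then at $p=\bar\tau-t$ we have $Y(p)+X(p)\ge a$ and $\bar Z(p)\le a-tW_h$. Each event thus forces $|X(p)-pW_h|\ge tW_h$ at one fixed time $p$. By Chebyshev's inequality,
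\[
\E|\tau-\bar\tau|\le\int_0^\infty\min\Big\{1,\frac1{2k^2t^2}\Big\}\,dt=\frac{\sqrt2}{k}.
\]
Apply this to both games and to both levels in \eqref{eq:pivot}. We get $|\phi_i(f)-\phi_i(g)|\le4\sqrt2/k<6/k$.

\paragraph{Case 2: $w_{h+1}>W_h/k^2$ for all $k\le h\le H$.}
Now $W_{h+1}<(1-k^{-2})W_h$ in this range, so $W_H\le W_k/k^2<w_{k+1}$. In $g$, give player $H+1$ weight $W_H$ and all later players weight zero. For $i>H$, both indices are again at most $1/k$.

Fix $i\le H$, and let $Y(p)$ be the weight at time $p$ of the other players in $[H]$. In either game, the process $Z$ in \eqref{eq:pivot} lies between $Y$ and $Y+W_H$. Hence $\tau_Y(a-W_H)\le\tau_Z(a)\le\tau_Y(a)$ for every $a$. By \eqref{eq:pivot}, the expected length of this interval is the probability that a player of weight $W_H$, added to $[H]\setminus\{i\}$, is pivotal for the quota $a$. At least $k$ of the other players are heavier, so this is at most $1/k$ by Fact~\ref{fact:rank}. Using both levels, $|\phi_i(f)-\phi_i(g)|\le2/k$.
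\end{proof}

\subsection{Main algorithm for the Partial Shapley Indices Problem}

The algorithm does not need the input to come from a game.

\begin{theorem}\label{thm:shapalg}
Given any $S\subseteq[n]$, $a\in\R^S$ and $0<\eps\le1/2$, the deterministic algorithm below runs in time $O(n)+2^{\tilde O(1/\eps^8)}$ and outputs a game $g$ with
\[
\|\phi_S(g)-a\|\le\min_f\|\phi_S(f)-a\|+\eps ,
\]
where the minimum is over all games on $n$ players.
\end{theorem}

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\begin{enumerate}
\item Let $K$ be as in Theorem~\ref{thm:junta}. Let $J$ consist of the $\min\{K,|S|\}$ indices in $S$ with largest $a_i$, together with any $\min\{K,m\}$ missing voters.
\item Enumerate all games whose weights vanish outside $J$, and compute their Shapley indices.
\item Output one that minimizes $\|\phi_S(g)-a\|$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{proof}
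Apply Theorem~\ref{thm:junta} to an optimal $f$. In the resulting game, permute the players of $S$ so that their weights, and hence their Shapley indices, are ordered like the entries of $a$. By the rearrangement inequality this does not increase the distance to $a$. Permuting the missing voters does not change the distance. We may therefore assume that the weights vanish outside $J$, which proves the guarantee.

Step 1 takes time $O(n)$ by linear-time selection. Since $|J|\le2K$, Step 2 enumerates $2^{O(K^2\log K)}$ integer representations \cite{MTT}, and the indices of each can be computed in time $2^{O(K)}$. Coordinates outside $J$ contribute the same amount for every candidate and can be ignored in Step 3.
\end{proof}

\subsection{Hardness for inverse polynomial accuracy}

\begin{theorem}\label{thm:shaplb}
The Partial Shapley Indices Problem with $\eps=n^{-5}$ is NP-hard. Under ETH, there is a constant $c>0$ such that the problem cannot be solved in time $\poly(n)\cdot2^{1/\eps^c}$.
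\end{theorem}

\begin{proof}
We give a polynomial-time reduction from 3-Partition with unary input. Composing it with a polynomial reduction from 3SAT yields the second statement, since $1/\eps$ is then polynomial in the size of the formula. Let the items have sizes $s(y)$, with $3q$ items and target sum $B$. We may assume that the instance is large.

\paragraph{The players.}
The \emph{core} $V$ consists of:
\begin{itemize}
\item $q$ \emph{rows} $r=1,\dots,q$;
\item one \emph{column} of each height $j=1,\dots,B$, and $qB$ columns of height $0$;
\item the $3q$ \emph{items}, which are the only missing players.
\end{itemize}
Let $v=|V|$. Add a \emph{leader}, numbered $0$, and enough \emph{padding players} to make $n=v^5$. Put $\pi_i=1$ for rows, $\pi_i=3$ for columns, and $\pi_i=0$ for items. A triple $T\subseteq V$ has $\pi(T):=\sum_{i\in T}\pi_i=4$ exactly when it consists of a row, a column and an item.

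\paragraph{The intended game.}
Suppose that a valid partition places item $y$ in set $r(y)$. Give the core player $i$ the weight $\Lambda^2+\Lambda\pi_i+\eta_i$, where $\Lambda$ is large and
\[
\eta_i=\begin{cases}(B+1)r&\text{for row }r,\\ j&\text{for a column of height }j,\\ -(B+1)r(y)-(B+1-s(y))&\text{for item }y.\end{cases}
\]
Give each padding player the weight $\theta_1=3\Lambda^2+4\Lambda$. Give the leader the total weight $W$ of all other players, and let the quota be $W+\theta_1$. Call this game $f$. The leader belongs to every winning coalition. In any game with this property, call a set $T$ of other players \emph{good} if $T\cup\{0\}$ wins, and \emph{bad} otherwise.

In $f$, every set containing a padding player is good. Subsets of $V$ of size at most two are bad, and those of size at least four are good. Triples with $\pi(T)>4$ are good, and triples with $\pi(T)<4$ are bad. The number of items that form a good triple with row $r$ and a column of height $j$ is
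\[
c^*(r,j)=3(r-1)+\#\{y:r(y)=r,\ s(y)>B-j\}.
\]
Summing over all $(q+1)B$ columns, or over all rows, gives
\begin{equation}\label{eq:margins}
\text{row $r$: }\ 3(r-1)(q+1)B+B,\qquad\quad\text{height $j$: }\ 3\tbinom q2+\#\{y:s(y)>B-j\}.
\end{equation}
These sums do not depend on the partition. Hence neither does the number of good triples in $V$, nor the number $\deg(i)$ of them that contain a given row or column $i$.

Let $\omega_t=1/(n\binom{n-1}t)$ be the probability that the predecessors of a player form a specified $t$-set. Let $N_t$ be the number of bad $t$-sets. Then
\begin{align*}
1-\phi_0(f)&=\textstyle\sum_{t\le3}N_t\omega_t,\\
\phi_i(f)&=\textstyle\sum_{t\le3}N_t\omega_{t+1}&&\text{for padding players }i,\\
\phi_i(f)&=\omega_3\deg(i)+\omega_4\big(N_3-\tbinom{v-1}2+\deg(i)\big)&&\text{for rows and columns }i.
\end{align*}
The reduction outputs these values, which it can compute without knowing a partition. We show that if a partition exists, then any game $g$ within $\eps$ of these values yields one.

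\paragraph{Recovering the degrees.}
Since $\binom vs\omega_s\le\frac1n(\frac v{n-1})^s$ and $v^4=o(n)$, for $0\le t\le3$ we have
\begin{equation}\label{eq:layers}
\eps+\sum_{s>t}\binom vs\omega_s+\sum_{s\ge t}\binom vs\omega_{s+1}=o(\omega_t).
\end{equation}
In particular $1-\phi_0(g)=(1+o(1))/n$. So the leader is pivotal in $g$ when arriving first or when arriving last. After passing to the dual if necessary, the leader is pivotal when arriving last, and therefore belongs to every winning coalition. The empty set is bad, because $\phi_0(g)<1$. Writing $N'_t$ for the number of bad $t$-sets in $g$, we have $1-\phi_0(g)=\sum_tN'_t\omega_t$.

Let $V'$ be the set of players that are bad as singletons in $g$. Comparing the two expressions for $1-\phi_0$ gives $|V'|\omega_1\le v\omega_1+o(\omega_1)$, so $|V'|\le v$. Every bad set lies in $V'$, and hence $N'_t\le\binom vt$. Applying \eqref{eq:layers} with $t=1,2,3$ in turn shows that the integers $N'_t$ and $N_t$ are equal for $t\le3$. Thus $|V'|=v$ and all pairs in $V'$ are bad. By \eqref{eq:layers}, every $i\in V'$ satisfies
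\[
\phi_i(g)=\omega_3\deg'(i)+o(\omega_3)=o(\omega_1),
\]
where $\deg'(i)$ counts the good triples of $g$ in $V'$ that contain $i$. Padding players have prescribed indices of at least $\omega_1$, so none of them is in $V'$. Hence $V'=V$. It follows that $\deg'(i)=\deg(i)$ for all rows and columns, and that $f$ and $g$ have equally many good triples in $V$.

\paragraph{Recovering the partition.}
The sum of $\pi(T)-4$ over the good triples $T\subseteq V$ depends only on their number and on the degrees of the rows and columns. It is therefore the same for $g$ as for $f$. The game $f$ maximizes this sum term by term, so $g$ agrees with $f$ on all triples with $\pi(T)\ne4$. Consequently the matrix $c$, which counts the items forming a good triple in $g$ with a given row and column, has the sums \eqref{eq:margins}.

Because $g$ is a weighted game, any two columns of $c$ are entrywise comparable. By \eqref{eq:margins}, the columns of height $0$ therefore coincide, and $c(r,j)$ is nondecreasing in $j$. For $1\le s\le B$ put
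\[
\lambda(r,s)=c(r,B-s+1)-c(r,B-s)\ge0 .
\]
The column sums show that $\sum_r\lambda(r,s)$ is the number of items of size $s$. So we can distribute the items among the rows, with row $r$ receiving $\lambda(r,s)$ items of size $s$. The row sums give
\[
(q+1)B\cdot c(r,0)+\sum_ss\,\lambda(r,s)=3(r-1)(q+1)B+B .
\]
The total size $\sum_ss\,\lambda(r,s)$ received by row $r$ lies in $[0,qB]$ and is congruent to $B$ modulo $(q+1)B$. It therefore equals $B$, and we have found a valid partition. The partition can be checked directly, so the reduction never accepts an instance that has none.
\end{proof}

The quota of the intended game is a $\frac12+o(1)$ fraction of the total weight. The hardness thus persists under the restriction on the threshold imposed in \cite{BDSV}.

\end{document}
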